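# Nonvanishing and abundance for adjoint divisors in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,\Delta)$ be a projective log canonical pair of any dimension in characteristic $p>0$ that has a log resolution. We prove that every nef divisor $K_X+\Delta+A$ with $A$ ample is abundant, and that abundance holds for $K_X+\Delta$ in numerical dimension zero. We also prove a pseudo-effectivity theorem for relative log canonical divisors, and the invariance of the canonical volume in smooth families in positive and mixed characteristic. All four results come from a two-term Riemann–Roch inequality for graded linear series.

## 1. Introduction

Fukuda [Fu] proved that a nef log canonical divisor of positive Iitaka dimension on a complex dlt fourfold is semiample. The underlying question is whether numerical positivity of a log canonical divisor produces sections.

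In characteristic zero, two basic cases have long been known in all dimensions: nef divisors $K_X+\Delta+A$ with $A$ ample (Shokurov [Sh], Kawamata), and numerical dimension zero (Kawamata, Nakayama [Na], Gongyo [Go]). A proof of the full abundance conjecture in characteristic zero has now been announced [OAI]; we do not use it. The classical arguments, like Fukuda's, rest on vanishing theorems or Hodge theory. We prove abundance, in the sense $\kappa=\nu$, for these two cases in every positive characteristic and every dimension.

Throughout, $k$ is algebraically closed of characteristic $p>0$, and boundaries have rational coefficients. A *log resolution* of $(X,\Delta)$ is a projective birational morphism from a smooth variety on which the strict transform of $\Delta$ and the exceptional divisors have simple normal crossings (snc). It exists trivially if $X$ is smooth and $\Delta$ is snc, and it always exists in dimension at most three [CP].

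**Theorem A (nonvanishing).** *Let $(X,\Delta)$ be a projective log canonical pair over $k$ that has a log resolution, and let $A$ be an ample $\mathbb Q$-divisor. If $D=K_X+\Delta+A$ is nef, then $\kappa(D)=\nu(D)$. In particular $H^0(X,mD)\neq0$ for some $m>0$.*

For example, every nef divisor on a smooth Fano variety over $k$ is abundant.

Recall that $\kappa_\sigma(D)=0$ means that $D$ is pseudo-effective and $h^0(mD+A)$ is bounded in $m$ for every ample $A$.

**Theorem B (abundance in numerical dimension zero).** *Let $(X,\Delta)$ be as in Theorem A. If $\kappa_\sigma(K_X+\Delta)=0$, then $\kappa(K_X+\Delta)=0$. In particular, $K_X+\Delta\equiv0$ implies $K_X+\Delta\sim_{\mathbb Q}0$.*

**Theorem C (positivity).** *Let $f:X\to Z$ be a surjective morphism of smooth projective varieties over $k$, with generic fibre $F$. Let $\Delta$ be an snc boundary such that $(K_X+\Delta)|_F$ is pseudo-effective.*

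1. *For every very ample $H$ on $Z$, the divisor $K_X+\Delta+(\dim Z+1)f^*H$ is pseudo-effective.*
2. *If $F$ is geometrically connected, and $F$ and all strata of $\Delta|_F$ are smooth over $k(Z)$, then $K_{X/Z}+\Delta$ is pseudo-effective.*

**Theorem D (deformation invariance).** *Let $R$ be a discrete valuation ring of residue characteristic $p$, and let $\mathcal X\to\operatorname{Spec}R$ be smooth and projective with geometrically connected fibres. Let $P$ be a relatively nef $\mathbb Q$-divisor. Then $K_{\mathcal X/R}+P$ has the same volume on both fibres. In particular, being of general type and having pseudo-effective canonical class are deformation invariant.*

### Previous results

*Threefolds.* The basepoint-free theorem for klt threefolds holds for $p>5$ [BW]. Abundance for threefolds is proved for $p>42$ in [BWX], which also reports an announced proof for $p>3$.

*Theorems A and B.* In arbitrary dimension, the best results known to me concern two extreme cases.

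- Cascini, Tanaka and Xu [CTX] proved that a nef divisor $K_X+\Delta+A$ of maximal nef dimension is big.
- Fan and Zhang [FZ], extending Ejiri [Ej], proved that $K_X+\Delta+P\equiv0$ implies $K_X+\Delta+P\sim_{\mathbb Q}0$ when $P$ is semiample and $(X,\Delta)$ is strongly $F$-regular of index prime to $p$.

Neither result needs a log resolution. Theorem A treats all nef dimensions. Theorem B allows log canonical singularities and any index. It also does not assume nefness, so it is new even for smooth $X$ with $\Delta=0$.

*Theorem C.* Patakfalvi proved positivity of $K_{X/Z}$ under $F$-purity and relative nefness assumptions [P1], and when the geometric generic fibre is integral and not uniruled [P2]. In characteristic $p$, even smooth varieties of general type can be uniruled. Part (2) fails without a hypothesis on the singularities of the geometric generic fibre [CEKZ].

*Theorem D.* Individual plurigenera can jump [KU, Su]. For surfaces, invariance results follow from the minimal model program [KU, EH]. I know of no earlier result in arbitrary dimension beyond the immediate case where $K+P$ is nef on the special fibre.

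We do not prove that the divisor in Theorem A is semiample, so the full basepoint-free theorem is not claimed.

### Method

Frobenius relates $h^0(pmD)$ to $h^0(\mathcal O(mD)\otimes \mathrm{Fr}_*\mathcal O_X)$, and $c_1(\mathrm{Fr}_*\mathcal O_X)$ is a multiple of $K_X$. This bounds the second term of $h^0(mD)$ from below for every big $D$. It also bounds from above the second term of an arbitrary graded linear series on a regular variety (§3). So when a complete linear series degenerates to a series on a regular variety, its degree against the canonical class can only drop.

Degenerating to the normal bundle of the generic fibre gives Theorem C (§4). Applying this to models over $\overline{\mathbb F}_p$ gives Theorem B (§5), and applying it again to the nef reduction gives Theorem A (§6). Degenerating to a special fibre gives Theorem D (§7).

A Weil $\mathbb Q$-divisor $B$ on a normal projective variety is called *pseudo-effective* if $B+\varepsilon A$ is big for $A$ ample and all rational $\varepsilon>0$. This property is preserved by limits and by birational or finite push-forward. For $\mathbb Q$-Cartier divisors it is preserved by surjective pull-back.

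## 2. Graded linear series

In §§2–3, $\Bbbk$ is an infinite field of characteristic $p$ with $e=[\Bbbk:\Bbbk^p]<\infty$, and $\mathcal K/\Bbbk$ is a function field of dimension $n\ge1$. Put $\rho=[\mathcal K:\mathcal K^p]=ep^n$.

A *model* is a normal projective $\Bbbk$-variety with function field $\mathcal K$. A *b-divisor* $E$ is a Cartier divisor on some model, identified with its pull-backs. Its *trace* $E_X$ on a model $X$ is the Weil divisor obtained by push-forward. Every Weil divisor $B$ on $X$ is a trace: use the normalized blow-up of $\mathcal O_X(-B)$. Spaces of sections are regarded as subspaces of $\mathcal K$. Dimensions and intersection numbers are taken over $\Bbbk$.

We use three standard facts about nef classes, valid over any field [Laz, Cu].

- Their intersection numbers do not decrease when a factor is replaced by a larger nef class.
- (Khovanskii–Teissier) $M^{n-1}\cdot N\ge (M^n)^{\frac{n-1}n}(N^n)^{\frac1n}$, and $M\mapsto (M^n)^{1/n}$ is superadditive.
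- (Siu) $\operatorname{vol}(M-N)\ge M^n-nM^{n-1}\cdot N$.

If $L$ and $A$ are very ample on a model $X_0$, there is a constant $C$ such that every Weil divisor $N\le mL$ on a model dominating $X_0$ satisfies
$$h^0(N)-h^0(N-A)\le Cm^{n-1}.\tag{1}$$
Indeed, choose $A$ in its linear system so that its pull-back shares no component with $mL-N$. Then $H^0(N)/H^0(N-A)$ embeds in $H^0(mL)/H^0(mL-A)$.

For a finite-dimensional subspace $0\ne U\subset\mathcal K$, let $\operatorname{Mov}U$ be the smallest b-divisor $M$ with $U\subset H^0(M)$. It is base point free, and $\operatorname{Mov}(UU')=\operatorname{Mov}U+\operatorname{Mov}U'$.

A *series* is a sequence of subspaces $W_m\subset\mathcal K$, $m\ge1$, such that $W_mW_l\subset W_{m+l}$, the ratios of elements of $W_1$ generate $\mathcal K$ over $\Bbbk$, and $W_m\subset H^0(mL)$ for a fixed b-divisor $L$. We may take $L$ very ample on a model $X_0$. Put $M_m=\operatorname{Mov}W_m$.

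The next lemma is Fujita approximation for graded series (cf. [LM]). We include a proof that works over $\Bbbk$.

**Lemma 2.1.** *The limits $\lim n!\dim W_m/m^n$ and $\lim M_m^n/m^n$ exist and are equal.*

*Proof.* The sequence $(M_m^n)^{1/n}$ is superadditive and $O(m)$, so the second limit $v$ exists. The ring $\bigoplus_jW_r^j$ is the homogeneous coordinate ring of a variety of degree $M_r^n$. Hence $\liminf n!\dim W_m/m^n\ge M_r^n/r^n$ for every $r$.

For the other inequality, choose $A$ very ample on $X_0$ and an injection $\mathcal O(-A)^{\oplus\rho}\to\mathrm{Fr}_*\mathcal O_{X_0}$. It induces such an injection on every higher model. Tensoring with a b-divisor $N$ gives $h^0(pN)\ge p^nh^0(N-A)$. With $N=p^jM_m$, inequality (1) gives
$$\frac{h^0(p^{j+1}M_m)}{p^{n(j+1)}}\ge\frac{h^0(p^jM_m)}{p^{nj}}-Cm^{n-1}p^{-j}.$$
Summing over $j\ge0$ yields $\dim W_m\le h^0(M_m)\le M_m^n/n!+2Cm^{n-1}$. ∎

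The common limit $v=\operatorname{vol}(W)$ is positive. Define the *functional* of $W$ by
$$\alpha(E)=\lim_{r=i!\to\infty}(M_r/r)^{n-1}\cdot E .$$
For nef $E$ the sequence is nondecreasing and bounded, so the limit exists for all $E$. The functional is linear and is nonnegative on pseudo-effective b-divisors. For big $E$,
$$\alpha(E)\ge v^{\frac{n-1}n}\operatorname{vol}(E)^{\frac1n}.\tag{2}$$
To see this, apply Khovanskii–Teissier to $\frac1l\operatorname{Mov}H^0(lE)\le E$ and use Lemma 2.1.

We twist a series by a b-divisor $E$ in one of two ways.

- **(S)** For any series $W$, put $\Gamma_m(E)=H^0(M_m+E)$.
- **(C)** If $W_m=H^0(X,mD)$ for a Weil divisor $D$ on a model $X$, put $\Gamma_m(E)=H^0(X,mD+E_X)$.

In both cases
$$\Gamma_m(E)\Gamma_l(E')\subset\Gamma_{m+l}(E+E'),\qquad H^0(M_m+E)\subset\Gamma_m(E).$$
The series $\Gamma_\bullet(0)$ contains $W$ and has the same moving parts, hence the same $v$ and $\alpha$. Write $h_m(E)=\dim\Gamma_m(E)$.

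For an integer $q\ge1$ put $W[E,q]_j=\Gamma_{qj}(jE)$. Since $M_1$ is big, this is a series for $q\gg0$. Whenever it is a series, put $v(E,q)=q^{-n}\operatorname{vol}W[E,q]$.

Parts (a) and (b) below are a form of the differentiability theorem of Boucksom, Favre and Jonsson [BFJ].

**Lemma 2.2.** *In both cases, for a fixed b-divisor $E$:*

(a) $v(E,q)\ge v+n\alpha(E)/q-O(q^{-2})$ *as* $q\to\infty$.

(b) $v(E,q)^{1/n}\le v^{1/n}\big(1+\frac{\alpha(E)}{qv}\big)$ *whenever $W[E,q]$ is a series.*

(c) $h_m(E)-h_m(0)=\frac{\alpha(E)}{(n-1)!}m^{n-1}+o(m^{n-1})$.

*Proof.* (a) For every $r$ we have $v(E,q)\ge\operatorname{vol}(M_r/r+E/q)$. Write $E=A-A'$ with $A,A'$ ample on some model. Apply Siu's inequality to $M_r/r+A/q$ and $A'/q$, and expand. The terms of order $q^{-2}$ are bounded independently of $r$, because $M_r/r\le L$. Now let $r=i!\to\infty$.

(b) We have $W[E,q]_j\,W[-E,r]_j\subset\Gamma_{(q+r)j}(0)$. Lemma 2.1 and Khovanskii–Teissier give
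$$q\,v(E,q)^{1/n}+r\,v(-E,r)^{1/n}\le(q+r)v^{1/n}.$$
Apply (a) to $v(-E,r)$ and let $r\to\infty$.

(c) It suffices to show that $(h_m(E+A)-h_m(E))/m^{n-1}\to\alpha(A)/(n-1)!$ for every $E$ and every base point free $A$.

On any given model, $|A|$ has members $A_1,A_2$ without common components. For a Weil divisor $N$, the spaces $H^0(N+A_1)$ and $H^0(N+A_2)$ lie in $H^0(N+A_1+A_2)$ and meet in $H^0(N)$. Thus $j\mapsto h_m(E+jA)$ is convex, and for $j\geq 1$
$$\frac{h_m(E)-h_m(E-jA)}{j}\le h_m(E+A)-h_m(E)\le\frac{h_m(E+jA)-h_m(E)}{j}.\tag{3}$$

Since $M_1$ is big, multiplication by fixed sections gives embeddings $\Gamma_{m-c}(0)\hookrightarrow\Gamma_m(E)\hookrightarrow\Gamma_{m+c}(0)$ for some $c$. Hence $n!\,h_m(E)/m^n\to v$.

Fix $q\gg0$ and write $m=qj+i$ with $0\le i<q$. As $qM_1\pm A$ is big, there is $c$ such that $\Gamma_{qc-i}(\pm cA-E)\ne0$ for all such $i$. So $\Gamma_m(E\pm jA)$ embeds in $W[\pm A,q]_{j+c}$. By (b),
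$$\limsup_{m}\frac{n!\,\big(h_m(E\pm jA)-h_m(E)\big)}{m^n}\le\pm\frac{n\alpha(A)}q+O(q^{-2}).$$
Insert this in (3), let $m\to\infty$, and then let $q\to\infty$. ∎

In case (C), part (c) shows that $\alpha(E)$ depends only on $E_X$. So $\alpha$ is defined on Weil $\mathbb Q$-divisor classes of $X$. If $E_X=D$, then $v(E,q)=(1+1/q)^nv$, and (a) and (b) give
$$\alpha(D)=\operatorname{vol}(D).\tag{4}$$

**Corollary 2.3.** *Let $W,W'$ be series of equal volume on function fields of the same dimension, possibly over different ground fields. Let $\alpha,\beta$ be their functionals and $\Gamma,\Gamma'$ their twists, of either kind. Let $E$ and $E'_q$ be b-divisors on the respective fields. Suppose that for all $q\gg0$, $W'[-E'_q,q]$ is a series and*
$$\dim\Gamma_{qj}(-jE)\le\dim\Gamma'_{qj}(-jE'_q)\quad\text{for all }j.$$
*Then $\limsup_q\beta(E'_q)\le\alpha(E)$.*

*Proof.* Lemma 2.2(a) for $W$ and Lemma 2.2(b) for $W'$ give $\beta(E'_q)\le\alpha(E)+O(1/q)$. ∎

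## 3. The second term of Riemann–Roch

**Theorem 3.1.** *Let $W$ be a series with volume $v$ and functional $\alpha$.*

1. *If $X$ is a regular model, then*
$$\dim W_m\le\frac{v}{n!}m^n-\frac{\alpha(K_X)}{2(n-1)!}m^{n-1}+o(m^{n-1}).$$
2. *If $W_m=H^0(X,mD)$ for a Weil divisor $D$ on an arbitrary model $X$, then the reverse inequality holds.*

*Proof.* Put $\mathcal F=\mathrm{Fr}_*\mathcal O_X$. On the regular locus it is locally free of rank $\rho$, by Kunz's theorem, and duality gives $\mathcal F^\vee\otimes\omega_X\cong\mathrm{Fr}_*\omega_X$. We take determinants. The Frobenius norm of a divisor class is $\rho/p$ times that class, up to torsion, so $-c_1(\mathcal F)+\rho K_X\sim_{\mathbb Q}c_1(\mathcal F)+\frac\rho pK_X$. This is the known formula (cf. [Ku])
$$c_1(\mathcal F)\sim_{\mathbb Q}\tfrac12\,e\,p^{n-1}(p-1)K_X.\tag{5}$$

Use the twists (S) for part 1 and (C) for part 2. Define $u_m$ by
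$$h_m(0)=\frac v{n!}m^n+\Big(u_m-\frac{\alpha(K_X)}{2(n-1)!}\Big)m^{n-1}.$$
By Lemma 2.1, $u_m=o(m)$.

*Part 1.* For a vector bundle $\mathcal V$ on $X$, put $h_m(\mathcal V)=h^0(\mathcal O(M_m)\otimes\mathcal V)$, computed on any sufficiently high model. On some model, $\mathcal V$ has a filtration with line bundle quotients. So Lemma 2.2(c) gives
$$h_m(\mathcal V)\le \operatorname{rk}\mathcal V\cdot h_m(0)+\frac{\alpha(c_1\mathcal V)}{(n-1)!}m^{n-1}+o(m^{n-1}).\tag{6}$$
There is an exact sequence of vector bundles $0\to\mathcal V\to\mathcal O(A)^{\oplus N}\to\mathcal Q\to0$ on $X$, so $h_m(\mathcal V)\ge Nh_m(A)-h_m(\mathcal Q)$. Applying (6) to $\mathcal Q$ and Lemma 2.2(c) to $A$ shows that (6) is an equality.

Let $\pi:X'\to X$ be a model on which $M_m$ is Cartier. The natural map $\pi^*\mathcal F\to\mathrm{Fr}_*\mathcal O_{X'}$ is generically an isomorphism, and it is injective because $\mathcal F$ is locally free. Hence
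$$h_m(\mathcal F)\le e\,h^0(pM_m)\le e\,h_{pm}(0).$$
By (5) and the equality in (6), this says that $u_{pm}\ge pu_m-\varepsilon_m$ with $\varepsilon_m\to0$. Iterating,
$$u_m\le p^{-j}u_{p^jm}+\sum_{i<j}p^{-i-1}\varepsilon_{p^im}.$$
For fixed $m$ the first term tends to $0$ as $j\to\infty$. Therefore $\limsup u_m\le0$. Since $\dim W_m\le h_m(0)$, part 1 follows.

*Part 2.* Filter $\mathcal F$ on $X$ so that the quotients are torsion free of rank one. Let $\mathcal O(B_1),\dots,\mathcal O(B_\rho)$ be their reflexive hulls, so that $\sum B_i\sim c_1(\mathcal F)$. Taking sections over the regular locus gives
$$e\,h^0(X,pmD)\le\sum_ih^0(X,mD+B_i).$$
By Lemma 2.2(c) and (5), $u_{pm}\le pu_m+o(1)$. The same iteration gives $\liminf u_m\ge0$. ∎

Comparing the two parts gives our main tool.

**Corollary 3.2.** *Let $H^0(X,mD)$ be a series as in (C), with functional $\alpha$. Let $W'$ be a series with functional $\beta$ on a regular projective variety $Y$ of the same dimension, possibly over another ground field. If $\dim W'_m=h^0(X,mD)$ for all $m$, then $\beta(K_Y)\le\alpha(K_X)$.*

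## 4. Positivity

**Theorem 4.1.** *Let $f:X\to Z$ be a surjective morphism of normal projective varieties over $k$, with generic fibre $F$, and let $d=\dim Z$. Let $\Delta\ge0$ be a Weil $\mathbb Q$-divisor on $X$. Let $P$ and $H$ be $\mathbb Q$-Cartier divisors on $X$ and $Z$ respectively. Assume:*

1. *$F$ is regular, and $\Delta|_F$ has snc support (with regular strata) and coefficients at most $1$;*
2. *the stable base locus of $P$ does not meet $F$;*
3. *for some $r>0$, $rH$ is Cartier and its sections separate $r(d+1)$-jets at some smooth point of $Z$;*
4. *$(K_X+\Delta+P)|_F$ is pseudo-effective.*

*Then $B=K_X+\Delta+P+f^*H$ is pseudo-effective.*

*Proof.* We may assume $d\ge1$. Put $n=\dim X$, $\Bbbk=k(Z)$ and $Y=F\times_\Bbbk\mathbb P^d_\Bbbk$. Then $Y$ is a regular projective $\Bbbk$-variety of dimension $n$, with function field $k(X)(u_1,\dots,u_d)$.

Let $H_\infty\subset Y$ be the hyperplane at infinity. For a b-divisor $N$ over $X$, write $N_F$ both for its restriction to the generic fibre and for the pull-back of that restriction to $Y$. Thus $K_Y\sim (K_X)_F-(d+1)H_\infty$.

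**Step 1: initial forms.** Let $z\in Z_\Bbbk(\Bbbk)$ be the tautological point. The morphism $X_\Bbbk\to Z_\Bbbk$ is flat over $z$, with fibre $F$. Choose a separating transcendence basis $x_1,\dots,x_d$ of $\Bbbk/k$. The functions $t_i=x_i\otimes1-1\otimes x_i$ are regular parameters at $z$.

The local ring of $X_\Bbbk$ at the generic point of $F$ is a localization of the domain $k(X)\otimes_k\Bbbk$. It is regular with parameters $t_i$. Its associated graded ring is $k(X)[u_1,\dots,u_d]$, where $u_i$ is the class of $t_i$.

For a finite-dimensional $k$-subspace $U\subset k(X)$, let $U^\natural\subset k(X)[u]$ be the $\Bbbk$-span of the initial forms of elements of $U\otimes_k\Bbbk$. Then
$$\dim_\Bbbk U^\natural=\dim_kU,\qquad U^\natural U'^\natural\subset(UU')^\natural,\qquad U\subset U^\natural .$$
We need two further properties.

(I) *If $U\subset H^0(N)$ for a b-divisor $N$, then all coefficients of elements of $U^\natural$ lie in $H^0(N_F)$.*

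Indeed, take a model $X'\to X$ on which $N$ is Cartier, with generic fibre $F'$. By flatness over $z$, on $X'_\Bbbk$ we have
$$\mathfrak m_z^j\mathcal O(N)/\mathfrak m_z^{j+1}\mathcal O(N)\cong\mathcal O_{F'}(N)\otimes_\Bbbk\mathfrak m_z^j/\mathfrak m_z^{j+1}.$$
These sheaves are torsion free on $F'$. So a section of order $j$ at the generic point of $F'$ has order $j$ along all of $F'$, and its initial form is a global section of the right side.

(II) *If $L$ is very ample on $X$ and $U\subset H^0(mL)$, then elements of $U^\natural$ have degree at most $bm$, where $b=L^n$.*

Indeed, the multiplicity of a member of $|mL|$ at a smooth geometric point is at most its degree.

**Step 2: the degenerate series.** Let $D$ be a big Weil divisor on $X$. After replacing $D$ by a multiple, $H^0(X,D)$ contains $s$, $sx_1,\dots,sx_d$, and $s$ times a set of generators of $k(X)$, for some $s\ne0$. Choose a very ample $L\ge D$. Put
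$$W_m=H^0(X,mD),\qquad W'_m=W_m^\natural .$$
The space $W_1'$ contains $W_1$ and the elements $su_i$. By (I) and (II), $W'_m\subset H^0(mL_F+bmH_\infty)$. So $W'$ is a series on $Y$ with $\dim W'_m=\dim W_m$.

Let $\alpha,\beta$ be the functionals of $W,W'$, and let $M_m,N_m$ be their moving parts. Since $W_m\subset W'_m$, we have $(M_m)_F\le N_m$.

We will apply Corollary 2.3 to inclusions of the form
$$\Gamma_{qj}(-jE)^\natural\subset H^0(N_{qj}-jE'_q).$$
For $q\gg0$, the space $\Gamma_q(-E)$ contains $W_1$ times a nonzero function. So the right sides automatically form a series.

**Step 3: the terms $P$ and $H$.** Let $E$ be Cartier on $X$ and let $0\ne U\subset H^0(E)$. Then
$$H^0(X,qjD-jE)^\natural\,(U^\natural)^j\subset W'_{qj},$$
so $H^0(X,qjD-jE)^\natural\subset H^0(N_{qj}-j\operatorname{Mov}U^\natural)$. Corollary 2.3 gives $\beta(\operatorname{Mov}U^\natural)\le\alpha(E)$.

Take $U=H^0(X,lP)$ with $l$ sufficiently divisible. By hypothesis 2, $\operatorname{Mov}U^\natural\ge lP_F$.

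Next take $U=H^0(Z,rH)$. Separation of jets is an open condition, so it holds at $z$. Hence $U^\natural$ contains all monomials in $u$ of degree at most $r(d+1)$, and $\operatorname{Mov}U^\natural\ge r(d+1)H_\infty$. We obtain
$$\alpha(P)\ge\beta(P_F),\qquad\alpha(f^*H)\ge(d+1)\beta(H_\infty).\tag{7}$$

**Step 4: the term $K_X+\Delta$.** Choose $l>0$ with $l\Delta$ integral. Let $S\ge0$ be the b-divisor defined by the ideal $\mathcal O_X(-l\Delta)$. Then $S_X=l\Delta$ and $S_F=l\Delta_F$.

For each $q$, we modify $Y$ so as to separate the positive and negative parts of the snc divisor $S_F-bqH_\infty$. Suppose that two components of its pull-back meet and have coefficients $a>0$ and $-a'<0$. Choose such a pair with $a+a'$ maximal and blow up their intersection. The exceptional divisor has coefficient $a-a'$, and every new intersecting pair of opposite signs has a smaller value of $a+a'$. So the process ends.

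We obtain a regular model $\mu:Y_q\to Y$, and every exceptional divisor lies over $H_\infty$. Let $G_q$ be the positive part of $\mu^*(S_F-bqH_\infty)$. On every higher model, $G_q=\max(0,S_F-bqH_\infty)$.

Let $\Sigma=\operatorname{Supp}\Delta_F+H_\infty$, and let $\Sigma_q$ be its reduced total transform. We blew up only strata, so $K_{Y_q}+\Sigma_q=\mu^*(K_Y+\Sigma)$. Thus
$$K_{Y_q}-\mu^*(K_Y+\Delta_F)=\mu^*(\Sigma-\Delta_F)-\Sigma_q.$$
Since $\Sigma-\Delta_F\ge H_\infty$, the right side has nonnegative coefficient along every divisor over $H_\infty$. Along the strict transform of a component of $\Delta_F$ with coefficient $\delta$, it has coefficient $-\delta$, while $G_q$ has coefficient $l\delta$. Therefore
$$K_{Y_q}+\tfrac1lG_q\ge\mu^*(K_Y+\Delta_F).\tag{8}$$

Now use the twists (S) of $W$, and put $U=H^0(M_{qj}-jS)\subset W_{qj}$. On one hand, $U^\natural\subset W'_{qj}\subset H^0(N_{qj})$. On the other hand, (I), (II) and $(M_{qj})_F\le N_{qj}$ give
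$$U^\natural\subset H^0\big(N_{qj}-j(S_F-bqH_\infty)\big).$$
Together these give $U^\natural\subset H^0(N_{qj}-jG_q)$. By Corollary 2.3, $\limsup_q\beta(G_q)\le\alpha(S)=l\alpha(\Delta)$. By Corollary 3.2, $\beta(K_{Y_q})\le\alpha(K_X)$ for every $q$. With (8) we get
$$\alpha(K_X+\Delta)\ge\beta(K_Y+\Delta_F).\tag{9}$$

**Step 5: conclusion.** Adding (7) and (9) and using hypothesis 4,
$$\alpha(B)\ge\beta\big((K_X+\Delta+P)_F\big)\ge0 .$$
This holds for every big $D$.

Let $A$ be very ample on $X$, and suppose that $B+tA$ is big for some rational $t>0$. Take $D=c(B+tA)$ with $c$ sufficiently divisible. By (4) and (2),
$$\operatorname{vol}(D)=\alpha(D)\ge ct\,\alpha(A)\ge ct\operatorname{vol}(D)^{\frac{n-1}n}(A^n)^{\frac1n}.$$
So $\operatorname{vol}(B+tA)\ge t^nA^n$ whenever $B+tA$ is big. By (1), the function $t\mapsto\operatorname{vol}(B+tA)$ is Lipschitz on bounded sets. It is positive for $t\gg0$, so it is positive for all $t>0$. ∎

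*Proof of Theorem C.* The generic fibre is a localization of $X$, so it is regular with snc boundary. Also $(d+1)H$ separates $(d+1)$-jets. So part 1 follows from Theorem 4.1.

For part 2, let $Z_s\to Z$ be the $s$-th iterate of Frobenius, where $Z_s=Z$ as a scheme. The scheme $X\times_ZZ_s$ is finite and flat over $X$, and it is integral because $F$ is geometrically integral. Its dualizing sheaf is the tensor product of the pull-backs of $\omega_{X/Z}$ and $\omega_{Z_s}$.

Let $X_s$ be its normalization, with maps $g:X_s\to X$ and $f_s:X_s\to Z_s$. Then $g^*K_{X/Z}+f_s^*K_{Z_s}-K_{X_s}$ is linearly equivalent to the conductor, which is effective. The smoothness hypothesis lets us apply Theorem 4.1 to $f_s$ and $g^*\Delta$. It follows that the pull-back by $g$ of
$$K_{X/Z}+\Delta+p^{-s}f^*\big(K_Z+(d+1)H\big)$$
is pseudo-effective. Push forward by $g$ and let $s\to\infty$. ∎

## 5. Abundance in numerical dimension zero

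Put $k_0=\overline{\mathbb F}_p$. Call a $\mathbb Q$-line bundle $L$ on an integral $k_0$-scheme $V$ *arithmetically pseudo-effective* if $L\sim_{\mathbb Q}\varphi^*\mathcal L$, where $\varphi:V\to\mathcal X$ is a dominant $k_0$-morphism to a normal projective $k_0$-variety and $\mathcal L$ is a pseudo-effective $\mathbb Q$-line bundle. This property is preserved by dominant pull-back.

**Lemma 5.1.** *Let $V$ be a normal projective variety over a field containing $k_0$. If $L$ is numerically trivial and arithmetically pseudo-effective, then $L\sim_{\mathbb Q}0$.*

*Proof.* Being torsion descends along alterations of normal varieties, by taking norms. So by [dJ], after a finite extension of the ground field, we may assume that $V$ is smooth and geometrically connected. Descend $V$ and $\varphi$ to a field finitely generated over $k_0$, and take a projective model on which $\varphi$ is a morphism. It then suffices to prove the following.

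> Let $g:\mathcal V\to T$ be a surjective morphism of normal projective $k_0$-varieties whose generic fibre $V$ is smooth and geometrically connected. Let $\mathcal L$ be a pseudo-effective line bundle on $\mathcal V$ such that $L=\mathcal L|_V$ is numerically trivial. Then $L$ is torsion.

We use induction on $\dim\mathcal V$. The case $\dim V=0$ is trivial. The case $\dim T=0$ holds because numerically trivial line bundles on projective $k_0$-varieties are torsion.

Note that $\mathcal L$ remains pseudo-effective on every integral member of a base point free linear system. Indeed, a nonzero section of $m(\mathcal L+\varepsilon A)$ is nonzero on the generic member. By semicontinuity, this bundle then has a nonzero section on every member. We apply the induction hypothesis to normalizations of such members.

*Case $\dim V\ge2$.* By Serre duality and Fujita vanishing, there is a very ample $A$ on $\mathcal V$ with $H^1(V,NL-A)=0$ for all $N\in\mathbb Z$. A general member of $|A|$ is integral, with smooth and geometrically connected generic fibre $V'$. By induction, $NL|_{V'}$ is trivial for some $N>0$. A trivializing section lifts to $V$, so the numerically trivial bundle $NL$ is trivial.

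*Case $\dim V=1$, $\dim T\ge2$.* We use Néron's specialization argument. Let $K=k_0(T)$, let $J$ be the Jacobian of $V$, and suppose that $\sigma=[L]\in J(K)$ is not torsion.

By the Lang–Néron theorem [La], $J(K)/J_0$ is finitely generated, where $J_0$ is the image of the $k_0$-points of the $K/k_0$-trace. The group $J_0$ is divisible and torsion. Choose a prime $\ell\ne p$ such that $J(K)[\ell]\subset J_0$ and $\sigma\notin\ell J(K)$.

Over a smooth dense open set $T^\circ\subset T$, the morphism $g$ is smooth, and $J[\ell]$ and $[\ell]^{-1}\sigma$ are finite étale covers. Let $T'$ be a general hyperplane section of $T$. By Bertini's irreducibility theorem [Jo, Théorème 6.3], each connected component of these covers stays connected over $T'\cap T^\circ$, and $g^{-1}(T')$ is irreducible. The latter is a generically reduced Cartier divisor in a normal variety, so it is integral.

Put $K'=k_0(T')$. The covers acquire no new sections over $K'$. So $\sigma$ is not divisible by $\ell$ in $J(K')$, and $J(K')[\ell]$ lies in the image of $J_0$. That image is divisible, so it contains all $\ell$-power torsion of $J(K')$. Hence every torsion point of $J(K')$ is divisible by $\ell$. Thus $\sigma$ is not torsion over $K'$, which contradicts the induction hypothesis for $g^{-1}(T')\to T'$.

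*Case $\dim V=\dim T=1$.* We may assume that the surface $\mathcal V$ is smooth. Let $\Phi$ be a fibre and let $\mathcal L=P+N$ be the Zariski decomposition. From $\mathcal L\cdot\Phi=0$ we get $P\cdot\Phi=N\cdot\Phi=0$. So $N$ is vertical, and the Hodge index theorem gives $P\equiv a\Phi$ with $a\in\mathbb Q$. As the ground field is $k_0$, we have $\mathcal L\sim_{\mathbb Q}N+a\Phi$. Restricting to $V$ finishes the proof. ∎

On a smooth variety, $N_\sigma(D)$ denotes the negative part of Nakayama's decomposition [Na]. It is the limit, as $\varepsilon\to0$, of the asymptotic fixed parts of $D+\varepsilon A$ for any ample $A$.

**Proposition 5.2.** *Let $(X,\Delta)$ be a projective log canonical pair over $k$ that has a log resolution. Let $P$ be a semiample $\mathbb Q$-divisor such that $D=K_X+\Delta+P$ is pseudo-effective. Suppose that either $E=0$, or $X$ is smooth and $E=N_\sigma(D)$ is a $\mathbb Q$-divisor. Then $D-E$ is arithmetically pseudo-effective.*

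*Proof.* Let $\mu:\tilde X\to X$ be a log resolution. Let $\tilde\Delta$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. By log canonicity, $K_{\tilde X}+\tilde\Delta+\mu^*P$ is $\mu^*D$ plus an effective exceptional divisor. So it is pseudo-effective.

All these data, including the components of $\tilde\Delta$ and $E$, are defined over a subfield $k_0(T)\subset k$, where $T$ is a normal projective $k_0$-variety. Choose normal projective models $\tilde{\mathcal X}\to\mathcal X\to T$ such that $D-E$ and $P$ extend to $\mathbb Q$-Cartier divisors $\mathcal L$ and $\mathcal P$ on $\mathcal X$. After adding to $\mathcal P$ the pull-back of an ample divisor on $T$, its stable base locus misses the generic fibre.

Apply Theorem 4.1 to $\tilde{\mathcal X}\to T$ and push forward to $\mathcal X$. We get a pseudo-effective Weil $\mathbb Q$-divisor $\mathcal D$ on $\mathcal X$ that induces $D$ on $X$.

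Let $\bar E$ be the closure of $E$ in $\mathcal X$, and let $\mathcal A$ be ample on $\mathcal X$. Fix $\delta>0$. For small $\varepsilon>0$, every effective divisor $\mathbb Q$-linearly equivalent to $\mathcal D+\varepsilon\mathcal A$ induces on $X$ a divisor $\ge(1-\delta)E$. So that divisor is itself $\ge(1-\delta)\bar E$. Letting $\varepsilon\to0$ and then $\delta\to0$, we see that $\mathcal D-\bar E$ is pseudo-effective.

Finally, $\mathcal L-(\mathcal D-\bar E)$ is $\mathbb Q$-linearly equivalent to a vertical divisor. So $\mathcal L$ becomes pseudo-effective after adding the pull-back of a suitable effective Cartier divisor on $T$. This does not change its pull-back to $X$. ∎

*Proof of Theorem B.* Replacing $(X,\Delta)$ by $(\tilde X,\tilde\Delta)$ as above preserves both $\kappa$ and the condition $\kappa_\sigma=0$. So assume that $X$ is smooth and $\Delta$ is snc, and put $D=K_X+\Delta$.

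By the main theorem of [CHMS], a pseudo-effective divisor with $\kappa_\sigma=0$ on a smooth projective variety over $k$ is numerically equivalent to its negative part. Thus $D\equiv E:=N_\sigma(D)$.

Every effective $\mathbb R$-divisor numerically equivalent to $D$ is $\ge E$, hence equal to $E$. So $E$ is the only point of a rational polyhedron, and it is a $\mathbb Q$-divisor. Proposition 5.2 and Lemma 5.1 give $D\sim_{\mathbb Q}E$. The uniqueness of $E$ gives $\kappa(D)=0$. If $D\equiv0$ on the original pair, then $\kappa(D)=0$ forces $D\sim_{\mathbb Q}0$. ∎

## 6. Proof of Theorem A

We may enlarge $k$ and assume that it is uncountable. Put $n=\dim X$.

We use the nef reduction of $D$ ([BCE]; see [CTX, §2] for characteristic $p$). It is a proper morphism $\varphi:U\to Z^\circ$ on a dense open set $U\subset X$, with $\varphi_*\mathcal O_U=\mathcal O_{Z^\circ}$, such that:

- $D$ is numerically trivial on the generic fibre $X_\eta$;
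- $D\cdot C>0$ for every curve $C$ through a very general point that is not contained in a fibre.

Let $d=\dim Z^\circ$. By Proposition 5.2 with $P=A$, the divisor $D$ is arithmetically pseudo-effective. So is its restriction to the normal variety $X_\eta$. By Lemma 5.1,
$$D|_{X_\eta}\sim_{\mathbb Q}0.$$
This proves the theorem if $d=0$, so assume $d\ge1$.

**Step 1: $D$ descends.** By flattening and normalization, we obtain normal projective varieties $X_1$ and $Z$ with the following properties. There is a birational morphism $X_1\to X$ that is an isomorphism near $X_\eta$. There is an equidimensional morphism $f_1:X_1\to Z$ with connected fibres and generic fibre $X_\eta$.

The pull-back of $D$ is $\mathbb Q$-linearly equivalent to a vertical $\mathbb Q$-Cartier divisor $G$. Since $G$ is nef, Zariski's lemma shows that it is a multiple of the fibre over each codimension one point of $Z$. By equidimensionality, $G=f_1^*D_Z$ for a Weil $\mathbb Q$-divisor $D_Z$.

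The divisor $D_Z$ is $\mathbb Q$-Cartier. Indeed, cutting $X_1$ by $n-d$ general hyperplanes and normalizing gives a finite surjective map $\tau:V\to Z'$ onto a neighbourhood $Z'$ of any given point of $Z$. There $(\deg\tau)D_Z$ is the norm of the $\mathbb Q$-Cartier divisor $G|_V$.

Thus $D_Z$ is nef, $\kappa(D)=\kappa(D_Z)$ and $\nu(D)=\nu(D_Z)$. It remains to show that $D_Z$ is big.

Let $z\in Z$ be the image of a very general point $x\in X$. Then $z$ is a smooth point and $f_1$ is flat at $x$. So every curve $C\subset Z$ through $z$ is dominated by a curve through $x$, and therefore $D_Z\cdot C>0$.

**Step 2: a model with regular generic fibre.** Let $(\tilde X,\tilde\Delta)$ be as in the proof of Proposition 5.2. Let $X'$ be the normalized graph of $\tilde X\dashrightarrow X_1$, with maps $\pi:X'\to X$ and $f:X'\to Z$. Let $\Delta'$ be the strict transform of $\tilde\Delta$.

The generic fibre $F$ of $f$ is a localization of $\tilde X$. So $F$ is regular and $\Delta'|_F$ is an snc boundary. The Weil $\mathbb Q$-divisor
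$$E=K_{X'}+\Delta'-\pi^*(K_X+\Delta)$$
is $\pi$-exceptional, and $E|_F\ge0$.

Let $H'$ be very ample on $Z$. Near $X_\eta$, the sheaf $\pi_*\mathcal O(-f^*H')$ is invertible and pulls back to $\mathcal O(-f^*H')$. Its twist by some multiple $rA$ is globally generated. Put $H_0=H'/(2r)$. Then the stable base locus of
$$P=\pi^*A-2f^*H_0$$
misses $F$. Moreover $(K_{X'}+\Delta'+P)|_F\sim_{\mathbb Q}E|_F\ge0$.

**Step 3: jets on the base.** This step adapts the cutting argument of [CTX]. Put $H_m=mD_Z+H_0$, an ample $\mathbb Q$-divisor. We claim that for each subvariety $V\ni z$ of $Z$ and all $m\gg0$,
$$H_m\cdot C\ge(d+2)\operatorname{mult}_zC\quad\text{for every curve }C\text{ with }z\in C\subset V.\tag{10}$$

We use induction on $s=\dim V$, the case $s=0$ being vacuous. A complete intersection curve in $V$ through $z$ shows that $D_Z\cdot H_0^{s-1}\cdot V>0$. So we can choose $m$ with $H_m^s\cdot V>(d+2)^s\operatorname{mult}_zV$.

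By counting dimensions, for large divisible $l$ there is a nonzero section of $lH_m|_V$ lying in $\mathfrak m_z^{l(d+2)}$. Then (10) holds for all curves not contained in its zero locus. The remaining curves lie in finitely many subvarieties through $z$ of smaller dimension. Increasing $m$ preserves (10), so the claim follows.

Take $V=Z$ and fix such an $m$. The Seshadri constant of $H_m$ at $z$ is at least $d+2$. The Seshadri constant equals the asymptotic order of jet separation ([Laz, Theorem 5.1.17], whose proof is characteristic free). So $H_m$ satisfies hypothesis 3 of Theorem 4.1.

**Step 4: $D_Z$ is big.** By Theorem 4.1, the divisor
$$K_{X'}+\Delta'+P+f^*H_m\ \sim_{\mathbb Q}\ (m+1)\pi^*D-f^*H_0+E$$
is pseudo-effective.

Suppose that $\nu:=\nu(D)=\nu(D_Z)$ is less than $d$. Intersect this divisor with the product of nef classes
$$\gamma=(\pi^*D)^\nu\cdot(\pi^*A)^{n-1-\nu}.$$
We have $\pi^*D\cdot\gamma=0$ by the definition of $\nu$, and $E\cdot\gamma=0$ because $E$ is exceptional. Hence $f^*H_0\cdot\gamma\le0$.

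On the other hand, $\pi^*A-f^*H_0$ is pseudo-effective. Replacing $d-\nu-1$ of the factors $\pi^*A$ by $f^*H_0$ gives
$$f^*H_0\cdot\gamma\ge\big(H_0^{d-\nu}\cdot D_Z^\nu\big)\,\big(A|_{X_\eta}\big)^{n-d}>0.$$
This is a contradiction. So $D_Z$ is big, and $\kappa(D)=\nu(D)=d$. ∎

## 7. Proof of Theorem D

After extending $R$, we may assume that its residue field is algebraically closed. Let $X_0$ be the special fibre and $X$ the geometric generic fibre, of dimension $n\ge1$. Write $K=K_{\mathcal X/R}$, and let $A$ be relatively very ample. By semicontinuity, volumes on $X_0$ are at least those on $X$.

It suffices to prove the reverse inequality when $P$ is relatively ample and $(K+P)|_X$ is big. Indeed, in general let
$$t_0=\inf\{t>0:(K+P+tA)|_X\text{ is big}\}.$$
The two volumes of $K+P+tA$ then agree for $t>t_0$, and by continuity for $t=t_0$. If $t_0>0$, both vanish at $t_0$, and hence both vanish at $0$.

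Let $D$ be a Cartier divisor, not containing $X_0$, whose class is a sufficiently divisible multiple of $K+P$. Put $v=\operatorname{vol}(D|_X)$. For a Cartier divisor $N$ on $\mathcal X$, let $W(N)$ be the image of
$$H^0(\mathcal X,N)\to H^0(X_0,N|_{X_0}).$$
The source is a free $R$-module, and the kernel consists of the multiples of a uniformizer. Hence $\dim W(N)=h^0(X,N|_X)$.

We may assume $W(D-A)\ne0$. Then $W'_m=W(mD)$ is a series on $X_0$ of volume $v$. Let $\beta$ be its functional and $N_m$ its moving parts.

**Equal characteristic.** Let $\alpha$ be the functional of the complete series of $D|_X$. Corollary 3.2 gives $\alpha(K)\ge\beta(K)$.

Let $E$ be a relatively very ample multiple of $P$. Then $W(qjD-jE)\,W(E)^j\subset W'_{qj}$, and $W(E)$ is base point free. Therefore
$$W(qjD-jE)\subset H^0(N_{qj}-jE|_{X_0}).$$
Corollary 2.3 gives $\alpha(P)\ge\beta(P)$. By (4) and (2),
$$v=\alpha(D)\ge\beta(D)\ge v^{\frac{n-1}n}\operatorname{vol}(D|_{X_0})^{\frac1n}.$$
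Thus $v\ge\operatorname{vol}(D|_{X_0})$.

**Mixed characteristic.** On $X$, the preceding argument used only a linear functional $\alpha$ with three properties:

- $\alpha(D)=v$;
- the lower bound for $h^0(X,mD)$ in Theorem 3.1(2);
- $\operatorname{vol}(D-E/q)\ge v-n\alpha(E)/q-O(q^{-2})$ for ample $E$.

We construct such a functional in characteristic zero. The ample class $P|_X$ is represented by a klt boundary, and $D|_X$ is big. By [BCHM] there is a log canonical model. This is a birational contraction $\psi:X\dashrightarrow X^c$ such that $D^c=\psi_*D$ is ample, $H^0(X,mD)=H^0(X^c,mD^c)$, and on a common resolution the pull-back $M$ of $D^c$ is at most the pull-back of $D$. We may assume that $D^c$ is Cartier.

Put $\alpha(E)=M^{n-1}\cdot E=(D^c)^{n-1}\cdot\psi_*E$. The first property is clear. The second is the two-term Riemann–Roch formula for an ample divisor on the normal variety $X^c$ [BHJ, Appendix A], since $\psi_*K_X=K_{X^c}$. The third is Siu's inequality for $M-E/q$. So the same argument gives $v\ge\operatorname{vol}(D|_{X_0})$.

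Finally, $K$ is big exactly when $\operatorname{vol}(K)>0$, and it is pseudo-effective exactly when $\operatorname{vol}(K+\varepsilon A)>0$ for all $\varepsilon>0$. This gives the last assertion of the theorem. ∎
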